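\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newenvironment{proof}[1][Proof]{\noindent{\sc #1.}\hspace{3mm}}{\qed}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
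\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{The continuous-time limit of Kyle's model of insider trading}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equilibria of Kyle's game with $N$ auctions converge as $N\to\infty$. The equilibria may be nonlinear, mixed or approximate, there may be several assets, and the insider's information is an arbitrary filtration. If the asset value is bounded, no condition is imposed on the equilibria. If it is only square integrable, we need a weak growth condition on the pricing rules. The insider's profit, the price process, the pricing rule and the price impact all have limits, which are the same for every sequence of equilibria and are given by a causal transport problem. In the models of Back, of Back and Pedersen, and of Campi, \c Cetin and Danilova, the limiting price is that of the known continuous-time equilibrium, and the market's beliefs converge to those of the dynamic Markov bridge. The limit also exists when there is no such bridge.

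\medskip
\noindent\textbf{AMS classification (2020):} 91G15, 91A27, 60F17, 60G44, 49Q22
\end{abstract}

\section{Introduction}

Consider a market in which $d$ assets of unknown value $v$ are traded in $N$ auctions, evenly spread over $[0,1]$. In the $n$-th auction an insider submits an order $x_n$ and noise traders submit an independent centred Gaussian order $z_n$ with covariance $I/N$. A market maker sees only $y_n=x_n+z_n$ and clears the market at the price
\[
P_n=\E[v\mid y_1,\dots,y_n].
\]
The insider learns about $v$ as time passes and maximizes $\E\sum_n(v-P_n)\cdot x_n$. This is the game of Kyle \cite{K}, with general values and dynamic information.

We determine what happens to its equilibria as $N\to\infty$. Maximize $\E[v\cdot W_1]$ over all Brownian motions $W$ that can be generated in real time from the insider's information and private randomization. Our main result, Theorem \ref{main}, says that along \emph{every} sequence of equilibria the insider's profit converges to the value of this problem, and the price converges to $\E[v\mid\cF^W_t]$ for an optimal $W$. The pricing rules and the price impacts converge as well. For bounded $v$ there is no hypothesis on the equilibria, and the profit converges at a rate that does not depend on the information structure.

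There are two reasons to want such a theorem. The first concerns the foundations of the continuous-time theory. Back \cite{B}, Back and Pedersen \cite{BP}, and Campi, \c Cetin and Danilova \cite{CCD} solve the model within a class of pricing rules chosen in advance, and their optimal strategies are absolutely continuous. To our knowledge, such solutions have been derived from the game that they idealize only for linear equilibria of Gaussian models. Kyle \cite{K} did this for one insider, and Choi and Larsen \cite{CL} recently did it for several. Caldentey and Stacchetti \cite{CS} treated a Gaussian flow of information with a random horizon, and found that the limit need not be an equilibrium of the continuous-time model. Back and Baruch \cite{BB}, \c Cetin and Xing \cite{CX}, and Li and Xing \cite{LX} obtained the continuous-time equilibrium as a limit of particular Glosten--Milgrom equilibria. All these proofs follow a constructed equilibrium to the limit. No such construction is at hand for the general game. K\"uhn and Lorenz \cite{KL}, who proved existence for finitely supported noise, showed that mixed strategies may be unavoidable, and uniqueness was established only recently even for one Gaussian auction \cite{MT}. Qiao and Zhang \cite{QZ} study all equilibria, but directly in continuous time.

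The second reason is the question left open by \cite{CCD}. The equilibrium there is a dynamic Markov bridge. It requires the signal to be a function of a Gaussian process whose variance stays ahead of that of the noise, and the authors suggest that no essentially different signal is possible. Theorem \ref{main} shows that these restrictions belong to the continuous-time formulation. Equilibrium prices in frequent auctions have a well-defined limit whatever the signal is.

The proof uses no information on the form of an equilibrium. For the upper bound we redraw each noise order from the market maker's posterior. This produces an exact Brownian motion $W$ for which $\E[v\cdot W_1]$ equals the insider's profit. For the lower bound we show that, against an arbitrary pricing rule, the insider can imitate any admissible $W$ by a chain of discrete Gaussian bridges. She can moreover add a small bet against any mispricing. The two bounds match, so the bet can earn nothing, and this identifies the prices.

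Some ingredients come from earlier work. De Meyer \cite{DM} proved that prices in a class of zero-sum market games converge to martingales of maximal variation; see also Gensbittel \cite{G}. The comparison of a payoff with a maximal Gaussian covariance is his idea, but his theorem does not cover Kyle's game, where prices are set by Bayes' rule and not by an opponent. Optimal transport was applied to the continuous-time model in \cite{BCEL,CENV}, and a causal version appears heuristically in \cite{ENV}. Causal transport itself is developed in \cite{L,ABZ}. Our bridges are a variant of Kyle's linear strategies, and the small bet is a form of Minty's monotonicity argument \cite{Mi}.

Section \ref{form} sets up the game, states the main theorem and its limitations, and proves the upper bound. Section \ref{gauss} constructs the bridges. The theorem is proved in Section \ref{general} and applied to the classical models in Section \ref{appl}. The Appendix contains the proofs of three auxiliary propositions.

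\section{Formulation of the problem and some auxiliary results}\label{form}

Let $(\Omega,\cG,\PP)$ be a probability space with a filtration $(\cG_t)_{t\in[0,1]}$, the insider's signal, and let $v\in L^2(\cG;\R^d)$. Put $v_-=\E[v\mid\bigvee_{t<1}\cG_t]$. We work freely on extensions of this space and ignore null sets. Throughout, $B$ is a standard $d$-dimensional Brownian motion, $\WW$ is its law on $\CC=C([0,1];\R^d)$, and $\gamma_s$ is the density of $N(0,sI)$. We write $|\cdot|$ for the Euclidean norm of a vector or matrix and $\|\cdot\|_q$ for the norm of $L^q(\PP)$. The letter $C$ denotes constants that depend only on $d$.

We call a $\sigma$-algebra $\cA$ on an extension \emph{available at time $t$} if $\PP(E\mid\cG)$ is $\cG_t$-measurable for every $E\in\cA$. Equivalently, $\cA$ and $\cG$ are conditionally independent given $\cG_t$. In that case $\cA\vee\cG_t$ is available at time $t$ and at all later times, and
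\begin{equation}\label{avail}
\E[\xi\mid\cA\vee\cG_t]=\E[\xi\mid\cG_t]\qquad\text{for all }\xi\in L^1(\cG).
\end{equation}
Availability is preserved if we adjoin random variables independent of $\cA\vee\cG$.

In the market with $N$ auctions put $h=1/N$ and $t_n=nh$. The insider's orders belong to a Borel set $A_N\subset\R^d$.

\begin{assumption}\label{orders}
$A_N$ contains the closed ball of radius $N^{-3/4}$ around the origin.
\end{assumption}
This assumption is in force throughout. Kyle's own choice is $A_N=\R^d$.

\begin{definition}
A \emph{strategy} $x$ consists of an extension with a filtration $(\cH_n)_{0\le n\le N}$ and random variables $x_n,z_n$, $1\le n\le N$, such that
\begin{enumerate}
\item $\cH_n$ is available at time $t_n$;
\item $x_n$ is $\cH_{n-1}$-measurable, square integrable and $A_N$-valued;
\item $z_n$ is $\cH_n$-measurable, has law $N(0,hI)$ and is independent of $\cH_{n-1}\vee\cG$.
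\end{enumerate}
We put $y_n=x_n+z_n$, $y^n=(y_1,\dots,y_n)$ and $\cY_n=\sigma(y^n)$, with $\cY_0$ trivial.
\end{definition}
These are just the randomized strategies. By the transfer theorem \cite[Ch.~6]{Kal}, each has the same joint law with the signal as one in which $x_n$ is a function of the signal up to time $t_{n-1}$, the past order flow and an independent uniform variable.

A \emph{pricing rule} $p$ is a family of Borel functions $p_n:(\R^d)^n\to\R^d$. The insider's profit is
\[
J(x,p)=\sum_{n=1}^N\E\big[(v-p_n(y^n))\cdot x_n\big],
\]
and it is defined when all the terms are integrable.

\begin{definition}
Let $\eps\ge0$. A pair $(p,x)$ is an \emph{$\eps$-equilibrium} if
\begin{itemize}
\item[\bf E1] $P_n:=p_n(y^n)=\E[v\mid\cY_n]$ for $1\le n\le N$;
\item[\bf E2] $J(x',p)\le J(x,p)+\eps$ for every strategy $x'$ whose profit is defined.
\end{itemize}
\end{definition}
We put $P_0=\E v$. Optimality is required only ex ante, so equilibria in the usual, stronger senses are $0$-equilibria.

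We next describe the limit.

\begin{definition}
A \emph{scheme} $S=((\cF_t),W)$ is a filtration on an extension, with $\cF_t$ available at time $t$ for each $t$, together with a standard $d$-dimensional $(\cF_t)$-Brownian motion $W$. Its \emph{value} is $\cV(S)=\E[v\cdot W_1]$. Its \emph{price} $P^S$ is a jointly measurable version of $\E[v\mid\cF_t]$. We put $\cV=\sup_S\cV(S)$.
\end{definition}

\begin{proposition}\label{opt}
There is a scheme $S^*$ with $\cV(S^*)=\cV$ whose filtration is generated by its Brownian motion. Every such scheme satisfies $P^{S^*}_1=v_-$.
\end{proposition}
Fix such a scheme. By martingale representation its price is
\begin{equation}\label{H}
H_t(W)=\E v+\int_0^t\lambda_s(W)\,dW_s,
\end{equation}
where $H:\CC\to\CC$ is Borel and $\lambda$ is a predictable matrix-valued functional.

For $w\in\CC$ let $\Delta_nw=w_{t_n}-w_{t_{n-1}}$. To a pricing rule we attach its size and its quote,
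\[
\kappa(p)^2=h\sum_{n=1}^N\E|p_n(\Delta_1B,\dots,\Delta_nB)|^2,\qquad
\bar p_t(w)=\int p_n(\Delta_1w,\dots,\Delta_{n-1}w,u)\gamma_h(u)\,du,
\]
the latter for $t\in[t_{n-1},t_n)$. Thus $\bar p_t(w)$ is the expected execution price of an infinitesimal order after the order flow $w$. It is defined $\WW$-a.e.\ when $\kappa(p)<\infty$. To a pair satisfying E1 we attach
\[
\lambda^N_n=h^{-1}\E[P_nz_n^\top\mid\cY_{n-1}],\qquad
\Xi_n=\sum_{i\le n}\E[z_i\mid\cY_i]=\sum_{i\le n}\big(y_i-\E[x_i\mid\cY_i]\big).
\]
The first is Kyle's lambda, the regression coefficient of the price on the current noise order. The second is the order flow net of the market maker's estimates of the informed orders.

We let the $N$-th market have its own value $v^N\in L^2(\cG;\R^d)$. The main case is $v^N=v$.

\begin{assumption}\label{growth}
$(p^N,x^N)$ is an $\eps_N$-equilibrium of the market with $N$ auctions and value $v^N$, where $\eps_N\to0$, $\|v^N-v\|_2\to0$ and
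\begin{equation}\label{G}
\kappa(p^N)=o(\sqrt N).
\end{equation}
\end{assumption}

\begin{theorem}\label{main}
Under Assumptions \ref{orders} and \ref{growth}, there are Brownian motions $W^N$, defined on extensions of the spaces of the equilibria, such that as $N\to\infty$:
\begin{enumerate}
\item[(i)] $J(x^N,p^N)\to\cV$;
\item[(ii)] $\E\max_n|P^N_n-H_{t_n}(W^N)|^2\to0$ and $\|P^N_N-v_-\|_2\to0$;
\item[(iii)] $\int_0^1|\bar p^N_t(B)-H_t(B)|\,dt\to0$ in probability;
\item[(iv)] $\sum_n\E\int_{t_{n-1}}^{t_n}|\lambda^N_n-\lambda_t(W^N)|^2dt\to0$;
\item[(v)] if $\lambda$ is invertible $dt\otimes\WW$-a.e., then $\E\max_n|\Xi^N_n-W^N_{t_n}|^2\to0$.
\end{enumerate}
If $v^N=v$ and $|v|\le K$, then (\ref{G}) holds automatically, and for every $N$
\begin{equation}\label{rate}
\cV-\eps_N-CKN^{-1/8}\le J(x^N,p^N)\le\cV .
\end{equation}
\end{theorem}

By (ii) the price processes converge in law, for the uniform distance, to $H(B)$. Since the sequence of equilibria is arbitrary, the convergence for bounded $v$ is uniform over all equilibria. In this sense the equilibrium of the game is asymptotically unique.

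Condition (\ref{G}) is a weak form of the requirement $\E\int_0^1H_t(B)^2dt<\infty$ that is placed on pricing rules in continuous time \cite{B}. The next two propositions show when it holds and that the theorem is not vacuous.

\begin{proposition}\label{size}
Let $(p,x)$ satisfy E1 in the market with $N$ auctions.
\begin{enumerate}
\item[(a)] If $|v|\le K$, then $\kappa(p)\le K$.
\item[(b)] If all orders are bounded by $r$, then $c\,\kappa(p)^2\le\log\E e^{c|v|^2}+N^2r^2/2$ for every $c>0$.
\item[(c)] If $p_n(y^n)=\E v+\sum_{i\le n}\Lambda_iy_i$ with constant matrices $\Lambda_i$, then $\kappa(p)\le\|v\|_2$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{exist}
If $A_N$ is bounded, then an $\eps$-equilibrium exists for every $\eps>0$.
\end{proposition}

\begin{remark}\rm
Besides bounded values, the theorem therefore covers \emph{all} equilibria in two further cases. One is an arbitrary $v\in L^2$ truncated at a level $K_N\to\infty$ with $K_N=o(\sqrt N)$. The other is a Gaussian or sub-Gaussian $v$ with orders capped at $o(N^{-1/2})$. By (c) it also covers Kyle's linear equilibria. Truncation, Proposition \ref{exist} and (iii) show in passing that $H$ does not depend on the choice of $S^*$.
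\end{remark}

\begin{remark}\rm
We do not know whether (\ref{G}) can be dropped for exact equilibria when both $v$ and the orders are unbounded. We do not prove the existence of exact equilibria, and we do not claim that the exponent $1/8$ is sharp.

The netting in the definition of $\Xi$ cannot be omitted in general. Suppose that $\cG_0$ is trivial and $A_N=\R^d$, so that $p_1=\E v$. Add any constant to $x_1$ and subtract it from the first argument of each $p_n$. This turns an equilibrium into another one with the same prices, so the raw order flows need not even be tight.
\end{remark}

We close this section with the upper bound, which is exact for every $N$.

\begin{lemma}\label{redraw}
Let $(p,x)$ satisfy E1. On an extension there is a scheme $S$ with $\cV(S)=J(x,p)$ and $P^S_{t_n}=P_n$ for all $n$, whose terminal $\sigma$-algebra $\cF_1$ is available at time $t_{N-1}$. In particular $J(x,p)\le\cV$.
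\end{lemma}
\begin{proof}
Take uniform variables $u_n$ and Brownian bridges $b^n$ from $0$ to $0$ of length $h$, independent of each other and of everything else. Use $u_n$ to draw $\tilde z_n$ from the conditional law of $z_n$ given $\cY_n$. Then $\tilde z_n$ is a function of $(y^n,u_n)$, and
\begin{equation}\label{copy}
(y^n,\tilde z_n)\ \text{has the same law as}\ (y^n,z_n).
\end{equation}
Put $\cF_{t_n}=\cY_n\vee\sigma(u_i,b^i:i\le n)$. Since $z_n$ is independent of $\cY_{n-1}$, (\ref{copy}) shows that $\tilde z_n$ has law $N(0,hI)$ and is independent of $\cF_{t_{n-1}}$. Let $W_0=0$ and
\[
W_t=W_{t_{n-1}}+\frac{t-t_{n-1}}h\,\tilde z_n+b^n_{t-t_{n-1}},\qquad t\in[t_{n-1},t_n].
\]
For $t_{n-1}<t<t_n$ put $\cF_t=\cF_{t_{n-1}}\vee\sigma(W_s:s\le t)$. Then $W$ is an $(\cF_t)$-Brownian motion. The $\sigma$-algebra $\cF_{t_n}$ is contained in the one generated by $\cH_{n-1}$, $z_n$ and the auxiliary variables, so it is available at time $t_{n-1}$. Hence $S=((\cF_t),W)$ is a scheme, and $P^S_{t_n}=\E[v\mid\cY_n]=P_n$.

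By E1, $\E[(v-P_n)\cdot y_n]=0$, and by independence $\E[v\cdot z_n]=0$. Therefore
\[
\E[(v-P_n)\cdot x_n]=\E[P_n\cdot z_n]=\E[P_n\cdot\tilde z_n]=\E[v\cdot\tilde z_n].
\]
Summing over $n$ gives $J(x,p)=\E[v\cdot W_1]$.
\end{proof}

\section{Gaussian bridges in discrete time}\label{gauss}

The following estimate is the heart of the paper. The pricing rule in it is arbitrary. It need not be rational, monotone or continuous.

\begin{proposition}\label{key}
There is a constant $C$ with the following property. Let $p$ be a pricing rule with
\[
\theta:=\frac{1+\kappa(p)}{\sqrt N}\le\frac1C,
\]
let $S=((\cF_t),W)$ be a scheme, and let $\delta\in[0,1]$. On an extension of the space of $S$ there are a strategy $x'$ and a continuous process $Y$ such that
\begin{gather}
J(x',p)\ge\cV(S)+\delta\,\E\int_0^1|P^S_t-\bar p_t(Y)|\,dt-C(1+\|v\|_2)\,\theta^{1/4},\label{key1}\\
\|\mathrm{Law}(Y)-\WW\|_{\rm TV}+\sup_{t}\|Y_t-W_t\|_2\le C(\delta+\theta^{1/8}).\label{key2}
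\end{gather}
\end{proposition}

The insider splits time into blocks. During each block she steers the order flow towards the increment of $W$ over the previous block, which she already knows. She aims at a date beyond the end of the block, so that her orders stay small. To these orders she adds a drift of size $\delta$ directed against the current mispricing.

\medskip
\begin{proof}
Write $\kappa=\kappa(p)$ and set
\[
k=\lceil N\theta^{1/2}\rceil,\qquad \ell=\lceil N\theta^{3/4}\rceil,\qquad \tau=kh,\qquad h'=h(1+1/\ell).
\]
Since $1/N\le\theta^2$ and $\kappa\le\theta\sqrt N$, we have
\begin{equation}\label{par}
\tau\le2\theta^{1/2},\qquad \frac\ell k\le2\theta^{1/4},\qquad \frac1\ell\le\theta^{5/4},\qquad \frac N{\ell^2}\le\theta^{1/2},\qquad \frac{\kappa\sqrt N}\ell\le\theta^{1/4}.
\end{equation}
We take $\theta$ so small that $\tau\le1/2$, $\ell\ge6$ and $N\ge16$.

\smallskip
\emph{Step 1: the bridges.} Let $m=\lfloor N/k\rfloor$ and $s_j=j\tau$. For $0\le j\le m$ let $I_j=\{n\le N:jk<n\le(j+1)k\}$. The last block is incomplete and may be empty. For $1\le j\le m-1$ put $G_j=W_{s_j}-W_{s_{j-1}}$. Adjoin variables $G_0,G_m\sim N(0,\tau I)$, $g_n\sim N(0,I)$ and $z_n\sim N(0,hI)$, independent of each other and of the scheme and the signal. We call them the auxiliary variables.

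Let $c^2=(k+\ell)h'/\tau$. For $n=jk+i\in I_j$ put $r_n=k+\ell-i+1$, and define recursively
\[
a_n=\frac1{r_n}\Big(cG_j-\sum_{n'\in I_j,\ n'<n}\eta_{n'}\Big)+\sqrt{h'(1-1/r_n)-h}\;g_n,\qquad \eta_n=a_n+z_n.
\]
The square root is real because $r_n\ge\ell+1$. Given $G_j$, the variables $(\eta_n)_{n\in I_j}$ are the first steps of a random walk with $N(0,h'I)$ increments, conditioned to be at $cG_j$ after $k+\ell$ steps. As $cG_j\sim N(0,(k+\ell)h'I)$, they are unconditionally independent with law $N(0,h'I)$. For $j\le m-1$ we also have
\begin{equation}\label{block}
\sum_{n\in I_j}\eta_n=\varrho G_j+R_j,\qquad \varrho=\frac{ck}{k+\ell}=\Big(\frac{k(1+1/\ell)}{k+\ell}\Big)^{1/2},
\end{equation}
where $R_j$ is a linear function of $(g_n,z_n)_{n\in I_j}$ with covariance $\frac{k\ell}{k+\ell}h'I$. By (\ref{par}), $|1-\varrho|\le\ell/k+1/\ell\le C\theta^{1/4}$.

For $n\in I_j$ put
\[
\cK_{n-1}=\cF_{s_{j-1}}\vee\sigma(\eta_1,\dots,\eta_{n-1}),
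\]
where $\cF_{s_{-1}}$ is trivial, and let $\cK_N=\cK_{N-1}\vee\sigma(\eta_N)$. The variables $G_j$ and $(g_n,z_n)_{n\in I_j}$ are jointly independent of $\cF_{s_{j-1}}$ and the $\eta$'s of earlier blocks. Within the block, both $\eta_n$ and $z_n$ are uncorrelated with the earlier $\eta$'s, and all these variables are jointly Gaussian. Hence $(a_n,z_n)$ is independent of $\cK_{n-1}$. Since $a_n$ is independent of $z_n$, it has law $N(0,(h/\ell)I)$, and
\begin{equation}\label{hidden}
\E[a_n\mid\cK_{n-1}\vee\sigma(\eta_n)]=\frac{\eta_n}{\ell+1}.
\end{equation}

\emph{Step 2: the drift.} Let $\pi_n=\E[v\mid\cK_{n-1}]$, and write $\sgn u=u/|u|$ with $\sgn0=0$. Define recursively
\[
q_n=\int p_n(y^{n-1},u)\gamma_h(u)\,du,\qquad \alpha_n=\delta\sgn(\pi_n-q_n),\qquad x_n=a_n+h\alpha_n,\qquad y_n=x_n+z_n.
\]
Then $\alpha_n$ is $\cK_{n-1}$-measurable, and $y_n=\eta_n+h\alpha_n$ has conditional law $N(h\alpha_n,h'I)$ given $\cK_{n-1}$. In particular $y^n$ has a density, so the $q_n$ are well defined.

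Let $\cH_n$ be generated by $\cF_{t_n}$, $G_0$, $G_m$, all the $g_i$, and $z_1,\dots,z_n$. It is available at time $t_n$. For $n\in I_j$ we have $s_j\le t_{n-1}$, so $x_n$ is $\cH_{n-1}$-measurable. Thus $x$ is a strategy, except that it may leave $A_N$. We correct this in Step 4. Let $Y$ interpolate the values $Y_{t_n}=y_1+\dots+y_n$ by independent Brownian bridges. Then $\bar p_t(Y)=q_n$ on $[t_{n-1},t_n)$.

Put $L_n(u)=\gamma_{h'}(u-h\alpha_n)/\gamma_h(u)$. A Gaussian integral gives
\begin{equation}\label{renyi}
\int L_n^4\gamma_h\,du=\big[(1+\tfrac1\ell)^3(1-\tfrac3\ell)\big]^{-d/2}\exp\Big(\frac{6h|\alpha_n|^2}{1-3/\ell}\Big)\le\exp\big(C(\ell^{-2}+h\delta^2)\big).
\end{equation}
Let $D=\prod_nL_n(y_n)$ and $d\PP^\circ=D^{-1}d\PP$. Under $\PP^\circ$ the conditional law of $y_n$ given $\cK_{n-1}$ is $N(0,hI)$, so $Y$ is a Brownian motion. Successive conditioning in (\ref{renyi}) gives $\E^\circ D^4\le\exp(C(\theta^{1/2}+\delta^2))$. This has two consequences. First,
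\[
\|\mathrm{Law}(Y)-\WW\|_{\rm TV}\le(\E^\circ D^2-1)^{1/2}\le C(\delta+\theta^{1/4}).
\]
Second, by H\"older's inequality,
\begin{equation}\label{holder}
\|f(Y)\|_{3/2}\le C\|f(B)\|_2\qquad\text{for every Borel function $f$ on }\CC .
\end{equation}

\emph{Step 3: the profit.} Write $P'_n=p_n(y^n)$ and $\kappa_n=\|p_n(\Delta_1B,\dots,\Delta_nB)\|_2$. Then $\|P'_n\|_{3/2}\le C\kappa_n$ and $\sum_n\kappa_n\le N\kappa$. We split the profit as
\[
\sum_n\E[(v-P'_n)\cdot x_n]=\sum_n\E[v\cdot a_n]-\sum_n\E[P'_n\cdot a_n]+h\sum_n\E[(v-P'_n)\cdot\alpha_n].
\]
The auxiliary variables are centred and independent of $v$. Hence (\ref{block}) and $1-s_{m-1}\le2\tau$ give
\begin{equation}\label{t1}
\sum_n\E[v\cdot a_n]=\sum_n\E[v\cdot\eta_n]=\varrho\,\E[v\cdot W_{s_{m-1}}]\ge\cV(S)-C\|v\|_2\theta^{1/4}.
\end{equation}
The price $P'_n$ is measurable with respect to $\cK_{n-1}\vee\sigma(\eta_n)$. So (\ref{hidden}) gives
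\begin{equation}\label{t2}
\sum_n|\E[P'_n\cdot a_n]|\le\frac1\ell\sum_n\|P'_n\|_{3/2}\|\eta_n\|_3\le C\frac{\kappa\sqrt N}\ell\le C\theta^{1/4}.
\end{equation}
For the third sum we have
\[
\E[(v-P'_n)\cdot\alpha_n]\ge\delta\,\E|\pi_n-q_n|-\E\big|\E[P'_n\mid\cK_{n-1}]-q_n\big|.
\]
By (\ref{renyi}), $\int(L_n-1)^2\gamma_h\,du\le C(\ell^{-2}+h)$. The Cauchy--Schwarz inequality then yields
\[
\big|\E[P'_n\mid\cK_{n-1}]-q_n\big|\le C(\ell^{-1}+\sqrt h)\Big(\int|p_n(y^{n-1},u)|^2\gamma_h(u)\,du\Big)^{1/2}.
\]
By (\ref{holder}) the last factor has expectation at most $C\kappa_n$. Since $(\ell^{-1}+\sqrt h)\kappa\le2\theta^{1/4}$, we obtain
\begin{equation}\label{t3}
h\sum_n\E[(v-P'_n)\cdot\alpha_n]\ge\delta h\sum_n\E|\pi_n-q_n|-C\theta^{1/4}.
\end{equation}
It remains to replace $\pi_n$ by $P^S$. Let $n\in I_j$ and $t\in[t_{n-1},t_n)$, and put $P^S_{s_{-1}}=\E v$. The $\sigma$-algebra $\cK_{n-1}$ contains $\cF_{s_{j-1}}$, and it is contained in the one generated by $\cF_{s_j}$ and the auxiliary variables. Hence both $\pi_n$ and $P^S_t$ are within $\|P^S_{s_{j+1}\wedge1}-P^S_{s_{j-1}}\|_2$ of $P^S_{s_{j-1}}$ in $L^2$. By orthogonality of martingale increments,
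\begin{equation}\label{t4}
\sum_n\int_{t_{n-1}}^{t_n}\E|\pi_n-P^S_t|^2dt\le4\tau\sum_{j=0}^m\|P^S_{s_{j+1}\wedge1}-P^S_{s_{j-1}}\|_2^2\le8\tau\|v\|_2^2 .
\end{equation}
Together, (\ref{t1})--(\ref{t4}) prove (\ref{key1}) with $x$ in place of $x'$.

\smallskip
\emph{Step 4: the order set.} Let $E_n=\{\max_{i\le n}|a_i|\le\frac12N^{-3/4}\}$ and $x'_n=x_n\mathbf1_{E_n}$. Since $h|\alpha_n|\le\frac12N^{-3/4}$, the orders $x'_n$ lie in $A_N$, and $x'$ is a strategy. On $E_n$ its first $n$ order flows are $y^n$. Each coordinate of $a_n$ has variance $h/\ell\le N^{-13/8}$, so $\PP(E_N^c)\le CN\exp(-N^{1/8}/C)$. The two profits therefore differ by at most
\[
\sum_n\|v-P'_n\|_{3/2}\|x_n\|_6\,\PP(E_N^c)^{1/6}\le CN(\|v\|_2+\kappa)\,\PP(E_N^c)^{1/6}\le C(1+\|v\|_2)\theta .
\]
This proves (\ref{key1}).

\smallskip
\emph{Step 5: the distance between $Y$ and $W$.} For $0\le j\le m-1$, (\ref{block}) gives
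\[
Y_{s_{j+1}}-W_{s_j}=\varrho G_0+(\varrho-1)W_{s_j}+\sum_{i\le j}R_i+h\sum_{n\le(j+1)k}\alpha_n .
\]
The $R_i$ are independent, so the four terms have $L^2$ norms at most $C\sqrt\tau$, $C\theta^{1/4}$, $C\sqrt{\ell/k}$ and $\delta$, respectively. Over any interval of length at most $2\tau$, both $Y$ and $W$ move by at most $C\sqrt\tau$ in $L^2$. With (\ref{par}) this completes the proof of (\ref{key2}).
\end{proof}

\section{Proof of the main result}\label{general}

We first identify the limit of the profits and of the pricing rules. We then show that every nearly optimal scheme has nearly the price $H$, and apply this to the schemes of Lemma \ref{redraw}.

Assumption \ref{growth} is in force. Write $J_N=J(x^N,p^N)$, $e_N=\|v^N-v\|_2$ and $\theta_N=(1+\kappa(p^N))/\sqrt N$, so that $\theta_N\to0$. Replacing $v$ by $v^N$ changes the value of any scheme by at most $\sqrt d\,e_N$, and its price at any time by at most $e_N$ in $L^2$.

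\subsection{Profits and pricing rules}

Apply Lemma \ref{redraw} to the equilibrium, and Proposition \ref{key} with $S=S^*$ and $\delta=0$, both for the value $v^N$. With E2 this gives, for large $N$,
\[
\cV-\sqrt d\,e_N-\eps_N-C(1+\|v^N\|_2)\theta_N^{1/4}\le J_N\le\cV+\sqrt d\,e_N .
\]
This proves (i).

Suppose that $v^N=v$ and $|v|\le K$. Dividing $v$, $p^N$ and $\eps_N$ by $K$, we may take $K=1$. Then $\theta_N\le2/\sqrt N$ by Proposition \ref{size}(a), and (\ref{rate}) follows for $N\ge C$. For the remaining $N$ it holds with a larger constant, since $\cV\le\sqrt d$ and $J_N\ge-\eps_N$ by comparison with not trading.

\begin{lemma}\label{minty}
Let $S_N=((\cF^N_t),W^N)$ be schemes with $\cV(S_N)\to\cV$. On extensions there are continuous processes $Y^N$ whose laws converge to $\WW$ in total variation, and such that, in probability,
\[
\int_0^1|P^{S_N}_t-\bar p^N_t(Y^N)|\,dt\to0,\qquad \sup_t|H_t(Y^N)-H_t(W^N)|\to0 .
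\]
\end{lemma}
\begin{proof}
Apply Proposition \ref{key} to $p^N$, $S_N$ and $v^N$, with a number $\delta_N$ to be chosen, and call the resulting process $Y^N$. By E2,
\[
\delta_N\,\E\int_0^1\big|\E[v^N\mid\cF^N_t]-\bar p^N_t(Y^N)\big|\,dt\le\chi_N,
\]
where
\[
\chi_N=|J_N-\cV(S_N)|+\eps_N+\sqrt d\,e_N+C(1+\|v^N\|_2)\theta_N^{1/4}.
\]
By (i), $\chi_N\to0$. The choice $\delta_N=1\wedge\sqrt{\chi_N}$ gives the first limit, and (\ref{key2}) gives the convergence in total variation.

In particular the processes $Y^N-W^N$ are tight in $\CC$. By (\ref{key2}) they tend to zero at each time, hence uniformly in probability. By Lusin's theorem, $H$ is uniformly continuous on compact sets of $\WW$-measure arbitrarily close to one. For large $N$ both $Y^N$ and $W^N$ lie in such a set with probability close to one. This gives the second limit.
\end{proof}

Take first $S_N=S^*$, for which $P^{S_N}=H(W^N)$. The lemma gives
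\[
\int_0^1|\bar p^N_t(Y^N)-H_t(Y^N)|\,dt\to0\qquad\text{in probability.}
\]
Since the laws of $Y^N$ converge to $\WW$ in total variation, this proves (iii).

Now take any schemes $S_N$ with $\cV(S_N)\to\cV$. By (iii) and convergence in total variation, the last display also holds for the processes $Y^N$ attached to them. Combining it with the two limits in the lemma, we obtain
\begin{equation}\label{stab}
\int_0^1|P^{S_N}_t-H_t(W^N)|\,dt\to0\qquad\text{in probability.}
\end{equation}

\subsection{Prices}

From now on $S_N=((\cF^N_t),W^N)$ is the scheme that Lemma \ref{redraw} attaches to the $N$-th equilibrium. Then $\E[v^N\cdot W^N_1]=J_N$, so $\cV(S_N)\to\cV$ and (\ref{stab}) applies.

By (\ref{H}), $M^N_t=P^{S_N}_t-H_t(W^N)$ is an $(\cF^N_t)$-martingale. Both of its terms are conditional expectations of square integrable variables with fixed laws, so $|M^N_t|^2$ is uniformly integrable in $(N,t)$. Hence (\ref{stab}) gives $\int_0^1\E|M^N_t|^2dt\to0$. The integrand is nondecreasing, and so
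\[
\|M^N_t\|_2\to0\qquad\text{for every }t<1 .
\]
Since $\cF^N_1$ is available at a time before $1$, (\ref{avail}) shows that $P^{S_N}_t=\E[v_-\mid\cF^N_t]$ for all $t\le1$. Also $\|v_-\|_2=\|H_1(B)\|_2$ by Proposition \ref{opt}. For $t<1$ it follows that
\[
\|v_--P^{S_N}_1\|_2^2\le\|v_--P^{S_N}_t\|_2^2=\|v_-\|_2^2-\|P^{S_N}_t\|_2^2\longrightarrow\|H_1(B)-H_t(B)\|_2^2 .
\]
By the triangle inequality through $P^{S_N}_t$ and $H_t(W^N)$, we also have
\[
\limsup_N\|v_--H_1(W^N)\|_2\le2\|H_1(B)-H_t(B)\|_2 .
\]
Letting $t\uparrow1$, we see that $P^{S_N}_1-v_-$ and $H_1(W^N)-v_-$ both tend to zero in $L^2$. Finally,
\[
P^N_n-H_{t_n}(W^N)=\E[v^N-H_1(W^N)\mid\cF^N_{t_n}],
\]
and the terminal value of this martingale has norm at most $e_N+\|M^N_1\|_2\to0$. Doob's inequality gives (ii).

\subsection{Price impact and order flow}

We drop the superscript $N$ from $P$, $W$ and $\cF$. Let $\mathcal L_N$ be the closed subspace of $L^2$ consisting of the sums $\sum_n\Lambda_n\Delta_nW$, where $\Lambda_n$ is a square integrable $\cF_{t_{n-1}}$-measurable matrix. Recall that $\Delta_nW=\tilde z_n$, and that $(P_n,\tilde z_n)$ is a function of $(y^n,u_n)$. By (\ref{copy}), the orthogonal projection of $P_N-P_0$ on $\mathcal L_N$ has coefficients
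\[
h^{-1}\E[P_n\tilde z_n^\top\mid\cF_{t_{n-1}}]=h^{-1}\E[P_nz_n^\top\mid\cY_{n-1}]=\lambda^N_n .
\]
By (ii), $P_N-P_0-\int_0^1\lambda\,dW\to0$ in $L^2$. The distance from $\int_0^1\lambda\,dW$ to $\mathcal L_N$ tends to zero, because $\lambda$ can be approximated by adapted step processes on the grids. Consequently
\[
\Big\|\sum_n\lambda^N_n\tilde z_n-\int_0^1\lambda\,dW\Big\|_2\to0,\qquad \sum_n\E|P_n-P_{n-1}-\lambda^N_n\tilde z_n|^2\to0 .
\]
By It\^o's isometry the first limit is (iv).

Let $\zeta_n=\tilde z_n-\E[z_n\mid\cY_n]$, so that $W_{t_n}-\Xi_n=\sum_{i\le n}\zeta_i$. By (\ref{copy}),
\[
\E[\zeta_n\mid\cY_n\vee\cF_{t_{n-1}}]=0,\qquad \E[|\zeta_n|^2\mid\cY_{n-1}]\le dh .
\]
Thus $\lambda^N_n\zeta_n$ is orthogonal to the $\cY_n$-measurable variable $P_n-P_{n-1}-\lambda^N_n\E[z_n\mid\cY_n]$. The second limit above then gives $\sum_n\E|\lambda^N_n\zeta_n|^2\to0$.

Denote the least singular value of a matrix by $\sigma_{\min}$. For $a>0$,
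\[
\sum_n\E|\zeta_n|^2\le a^{-2}\sum_n\E|\lambda^N_n\zeta_n|^2+dh\sum_n\PP\big(\sigma_{\min}(\lambda^N_n)<a\big).
\]
By (iv), the upper limit of the right-hand side is at most $d\,(dt\otimes\WW)(\sigma_{\min}(\lambda)\le2a)$. If $\lambda$ is invertible almost everywhere, this tends to zero with $a$. The $\zeta_n$ are martingale differences, so Doob's inequality gives (v). Theorem \ref{main} is proved.\qed

\section{Application: the Back--Pedersen equilibrium and dynamic Markov bridges as limits}\label{appl}

We now compute $H$ in the classical models.

\begin{example}\rm
Let $v$ be $\cG_0$-measurable. By Brenier's theorem \cite{Br} there is a convex function $\Gamma$ such that $\nabla\Gamma(B_1)$ has the law of $v$, and the pair $(\nabla\Gamma(B_1),B_1)$ has the largest expected inner product among all couplings of the two laws. At time $0$ draw $W$ from the law of $B$ given $\nabla\Gamma(B_1)=v$. This is an optimal scheme, so
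\[
H_t(w)=\E\,\nabla\Gamma(w_t+B_{1-t}).
\]
This is the pricing rule of Back \cite{B} for $d=1$, and of Back, Cocquemas, Ekren and Lioui \cite{BCEL} for $d>1$.
\end{example}

For dynamic information let $d=1$ and $U_t=\beta_{V(t)}$. Here $\beta$ is a Brownian motion and $V$ is continuous and nondecreasing, with $V(0)>0$ and $V(1)=1$. Let $(\cG_t)$ be generated by $U$, with $\cG=\cG_1$. Let $v=\phi(U_1)\in L^2$, where $\phi$ is continuous and strictly increasing.

This is the setting of \cite{BP}. It also contains the model of \cite[Section 5]{CCD}, whose signal becomes such a process $U$ after a time-dependent increasing change of the space variable. In these coordinates, and under conditions that include $V(t)>t$ for $t<1$, the equilibrium order flow of \cite{CCD} is the dynamic Markov bridge
\begin{equation}\label{dmb}
dX_t=dB_t+\frac{U_t-X_t}{V(t)-t}\,dt,\qquad X_0=0 .
\end{equation}
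It is a Brownian motion in its own filtration, it ends at $X_1=U_1$, and the law of $U_t$ given $\cF^X_t$ is $N(X_t,V(t)-t)$. The price is $F(t,X_t)$, where $F(t,y)=\E\,\phi(y+B_{1-t})$. All four features appear in the limit of the discrete equilibria.

\begin{corollary}\label{bridge}
Suppose that $V(t)\ge t$ for all $t$, and that Assumption \ref{growth} holds with $v^N=v$. If $\phi$ is bounded, this allows any sequence of equilibria. Then $J(x^N,p^N)\to\E[\phi(B_1)B_1]$ and:
\begin{enumerate}
\item $(\Xi^N_{\lfloor Nt\rfloor})_{t\in[0,1]}$ converges in law to a Brownian motion;
\item $\Xi^N_N-U_1\to0$ and $\max_n|P^N_n-F(t_n,\Xi^N_n)|\to0$ in probability;
\item for $t<1$, $\xi\in\R$ and $n=\lfloor Nt\rfloor$,
\[
\E\big[e^{i\xi(U_t-\Xi^N_n)}\,\big|\,\cY_n\big]\to e^{-\xi^2(V(t)-t)/2}\qquad\text{in probability.}
\]
\end{enumerate}
\end{corollary}
\begin{proof}
The path of $\beta$ up to time $V(t)$ is determined by $\cG_t$ and a Brownian bridge on $[0,V(0)]$ that is independent of $\cG$. Since $V(t)\ge t$, the process $\beta$ with its own filtration is a scheme. It is optimal, because $v$ is an increasing function of $\beta_1$. Hence $H_t(w)=F(t,w_t)$ and $\lambda_t(w)=F_y(t,w_t)>0$. Also $v_-=v$.

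Part (v) of Theorem \ref{main} now gives the first claim. By (ii), $\phi(W^N_1)-\phi(U_1)\to0$ in probability. As $\phi$ is strictly increasing, $W^N_1-U_1\to0$ in probability. The second claim follows from (ii), (v) and the continuity of $F$ on $[0,1]\times\R$.

For the third claim, (\ref{avail}) and the construction in Lemma \ref{redraw} give
\[
\E[e^{i\xi U_1}\mid\cF^N_{t_n}]=e^{-\xi^2(1-V(t))/2}\,\E[e^{i\xi U_t}\mid\cY_n],\qquad
\E[e^{i\xi W^N_1}\mid\cF^N_{t_n}]=e^{i\xi W^N_{t_n}-\xi^2(1-t_n)/2}.
\]
The difference of the left-hand sides tends to zero in $L^1$, and $W^N_{t_n}-\Xi^N_n\to0$ by (v).
\end{proof}

\begin{remark}\rm
If $\phi$ is Lipschitz with constant $L$, the price error is controlled by the profit gap. A primitive $\Phi$ of $\phi$ satisfies
\[
\Phi(w)\ge\Phi(u)+\phi(u)(w-u)+|\phi(w)-\phi(u)|^2/(2L).
\]
Take $w=W^N_1$ and $u=U_1$, which have the same law, and take expectations. Doob's inequality then yields
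\[
\E\max_n|P^N_n-F(t_n,W^N_{t_n})|^2\le8L\,\big(\cV-J(x^N,p^N)\big).
\]
For exact equilibria and bounded $\phi$, the right-hand side is $O(N^{-1/8})$ by (\ref{rate}).
\end{remark}

The corollary needs neither the strict inequality $V(t)>t$ nor any condition on the behaviour of $V$ near $1$. It therefore covers cases in which (\ref{dmb}) has no meaning; see \cite{FWY} and \cite[Section 2]{CCD} for the obstruction when $V(t)=t$. The last example shows what happens when information arrives too late even for $V(t)\ge t$ to hold.

\begin{example}\rm
Let $\phi(u)=u$, with no inequality imposed on $V$. Let $\underline V$ be the largest convex function on $[0,1]$ with $\underline V(0)=0$ and $\underline V\le V$, and put $\lambda_t=\underline V'(t)^{1/2}$. Then $\lambda$ is positive and nondecreasing, it increases only where $\underline V=V$, and $\underline V(1)=1$. We claim that
\[
\cV=\int_0^1\lambda_t\,dt,\qquad H_t(W)=\int_0^t\lambda_s\,dW_s .
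\]
Since $\underline V\le V$, the Brownian motion $W_t=\int_0^t\lambda_s^{-1}d\beta_{\underline V(s)}$ defines a scheme, and it has this value and this price.

Now take any scheme. We may assume that its filtration is generated by its Brownian motion, so that its price is $\int_0^t\mu_s\,dW_s$ for some $\mu$. By (\ref{avail}) this price equals $\E[U_t\mid\cF_t]$. Hence $Q(t):=\int_0^t\E\mu_s^2\,ds\le V(t)$. Using $\mu\le\lambda+(\mu^2-\lambda^2)/(2\lambda)$ and integrating by parts, we get
\[
\int_0^1\E\mu_t\,dt-\int_0^1\lambda_t\,dt\le\frac{Q(1)-1}{2\lambda_{1-}}+\frac12\int_{(0,1)}(Q-\underline V)\,d(-1/\lambda)\le0 ,
\]
which proves the claim. Thus the limiting price impact rises over time, and it does so only at moments when the price has caught up with the insider's information. Such a regime was found for linear equilibria with a random horizon in \cite{CS}.
\end{example}

\appendix
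\section{Appendix}

\begin{proof}[Proof of Proposition \ref{opt}]
Let $W^i$ be the Brownian motions of a maximizing sequence of schemes. Their laws are tight. By the compactness criterion for stable convergence \cite[Ch.~3]{HL}, there are a subsequence and a kernel $\mathsf K$ from $(\Omega,\cG)$ to $\CC$ such that $\E[f(W^i)\mid\cG]\to\mathsf Kf$ weakly in $L^2$ for every bounded continuous $f$. Under $\PP\otimes\mathsf K$ the second coordinate $W$ has law $\WW$. If $f$ depends only on the path up to time $t$, then $\mathsf Kf$ is a weak limit of $\cG_t$-measurable variables, and so it is $\cG_t$-measurable. By a monotone class argument, $W$ with its own filtration is a scheme. Since the $|W^i_1|^2$ are uniformly integrable, its value is $\cV$.

Let $((\cF_t),W)$ be an optimal scheme with $\cF=\cF^W$, and let $P$ be its price. Fix $s<1$ and a coordinate $i$, and put $\Delta=\E[v_i\mid\cG_s]-P_{s,i}$. Using an independent uniform variable, choose $\chi\in\{-1,1\}$ with
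\[
\E[\chi\mid\cG\vee\cF_s]=\tfrac12\big(\sgn\Delta-\E[\sgn\Delta\mid\cF_s]\big).
\]
Then $\chi$ is a fair sign independent of $\cF_s$, and $\cF_s\vee\sigma(\chi)$ is available at time $s$. By (\ref{avail}), $\E[\chi v_i]=\frac12\E|\Delta|$.

Take an independent Brownian motion $B$. Let $W'=W$ on $[0,s]$, and let
\[
W'_t=W_s+\chi\sgn(B_{1-s,i})\,B_{t-s}\qquad\text{for }t>s .
\]
Then $W'$ with its own filtration is a scheme. Optimality of $W$ gives
\[
\sqrt{\frac{1-s}{2\pi}}\;\E|\Delta|=\E[v\cdot(W'_1-W_s)]\le\E[v\cdot(W_1-W_s)]\le\sqrt{d(1-s)}\,\|P_1-P_s\|_2 .
\]
Divide by $\sqrt{1-s}$ and let $s\uparrow1$. We have $P_s\to P_1$ and $\E[v\mid\cG_s]\to v_-$ in $L^2$, so $P_1=v_-$.
\end{proof}

The two remaining proofs use a change of measure. For a strategy $x$ put
\[
D=\prod_{n=1}^N\frac{\gamma_h(y_n-x_n)}{\gamma_h(y_n)}=\exp\sum_{n=1}^N\Big(\frac{x_n\cdot y_n}h-\frac{|x_n|^2}{2h}\Big),\qquad d\PP^\circ=D^{-1}d\PP .
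\]
Then $\PP^\circ$ is a probability equivalent to $\PP$ that agrees with $\PP$ on $\cG$. Under $\PP^\circ$, each $y_n$ has law $N(0,hI)$ and is independent of $\cH_{n-1}\vee\cG$. In particular $y^N$ is independent of $\cG$ and has the law $\nu$ of $(\Delta_1B,\dots,\Delta_NB)$.

\medskip
\begin{proof}[Proof of Proposition \ref{size}]
Under E1 we have $\kappa(p)^2=h\sum_n\E^\circ|P_n|^2$. Since $\PP^\circ$ is equivalent to $\PP$, this gives (a).

For (b), Jensen's inequality and Bayes' formula give
\[
c|P_n|^2\le\log\E^\circ[e^{c|v|^2}D\mid\cY_n]-\log\E^\circ[D\mid\cY_n].
\]
Take expectations under $\PP^\circ$ and apply Jensen's inequality to each term. The first is at most $\log\E e^{c|v|^2}$. The second is at most $-\E^\circ\log D=\sum_n\E^\circ|x_n|^2/(2h)\le N^2r^2/2$.

In (c) the variables $\Lambda_iy_i=P_i-P_{i-1}$ are orthogonal, and $\E|\Lambda_iy_i|^2=\E|\Lambda_ix_i|^2+h|\Lambda_i|^2$. Hence
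\[
\E^\circ|P_n|^2=|\E v|^2+h\sum_{i\le n}|\Lambda_i|^2\le\E|P_n|^2\le\|v\|_2^2 ,
\]
as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Let the orders be bounded by $r$, and put
\[
\bar D(y^N)=\exp\sum_n\Big(\frac{r|y_n|}h+\frac{r^2}{2h}\Big).
\]
For every strategy $1/\bar D\le D\le\bar D$. By Bayes' formula and Jensen's inequality, for every $\sigma$-algebra $\cC\subset\cY_N$,
\begin{equation}\label{ui}
\E[\,|v|\mid\cC]\le\E|v|\;\E^\circ[\bar D\mid\cC]^2 .
\end{equation}
As a function of $y^N$, the right-hand side is bounded in $L^2(\nu)$, uniformly in $\cC$ and in the strategy.

For an integer $R$, partition $\R^d$ into the cubes of side $R^{-2}$ that fill $Q=[-R,R)^d$, and the complement of $Q$. Let $\mathsf c_n$ be the cell containing $y_n$. Call a rule \emph{coarse} if each $p_n$ depends only on $\mathsf c^n=(\mathsf c_1,\dots,\mathsf c_n)$.

To a strategy $x$ attach the finite vector $T(x)$ with the following entries: $\sum_n\E[v\cdot x_n]$, and $\PP(E)$, $\E[v\mathbf1_E]$ and $\E[x_n\mathbf1_E]$ for each $n$ and each event $E$ that prescribes the value of $\mathsf c^N$. The set of these vectors is bounded. It is convex, because two strategies can be mixed by an independent coin. Let $\mathcal T$ be its closure.

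The entries $\PP(E)$ are bounded away from zero, since $D\ge1/\bar D$. Hence the coarse rule $\E[v\mid\mathsf c^n]$ is a continuous function $p(T)$ of $T=T(x)$, and this function extends continuously to $\mathcal T$. The profit of $x$ against a coarse rule $p$ is a continuous function $j(T(x),p)$ that is affine in $T(x)$. By Kakutani's theorem some $T^*\in\mathcal T$ maximizes $j(\cdot,p(T^*))$ over $\mathcal T$. Choose $x$ with $T(x)$ close to $T^*$. Then $x$ is $\eps/2$-optimal against the rule $p$ given by $p_n=\E[v\mid\mathsf c^n]$.

Now keep the orders and the cells, but use fresh randomization to redraw each $y_n$ from $N(x_n,hI)$ conditioned on $\mathsf c_n$. The redrawn noise $y_n-x_n$ still has law $N(0,hI)$ and is independent of the past and of $\cG$. So we obtain a strategy, again called $x$, with the same $T(x)$. Let $p'$ be the rule that satisfies E1 for it. By Bayes' formula,
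\[
p'_n(u_1,\dots,u_n)=\frac{\E[v\,w\mid\mathsf c^n]}{\E[w\mid\mathsf c^n]},\qquad
w=\prod_{i\le n}\frac{\mathrm{vol}(\mathsf c_i)\,\gamma_h(u_i-x_i)}{\int_{\mathsf c_i}\gamma_h(u-x_i)\,du},
\]
for $u_1,\dots,u_n\in Q$, where the conditioning is on the cells of the $u_i$. On $Q$ the gradient of $\log\gamma_h(\cdot-x_i)$ is $O(R)$, and the cubes have diameter $O(R^{-2})$. So $w\to1$ uniformly as $R\to\infty$, and $|p'_n-p_n|\le o(1)\,\E[\,|v|\mid\mathsf c^n]$ on $Q^n$.

By (\ref{ui}), $p_n$ and $p'_n$ are bounded in $L^2(\nu)$ uniformly in $R$, and $\nu(Q^N)\to1$. It follows that $\int|p'_n-p_n|\bar D\,d\nu\to0$. For every strategy $x''$,
\[
|J(x'',p')-J(x'',p)|\le r\sum_n\int|p'_n-p_n|\bar D\,d\nu .
\]
Hence $(p',x)$ is an $\eps$-equilibrium when $R$ is large.
\end{proof}

\end{document}
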